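\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\kk}{\mathbf k}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\CC}{\mathscr C_{\g}}
\newcommand{\CG}{\mathscr C^{\mathrm{gr}}_{\g}}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\fg}{\mathsf v}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\gmod}{\text{-}\mathrm{gmod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}

\title[Graded lifts for quantum affine algebras]
{Graded lifts of the module categories\\ of quantum affine algebras}
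\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\CC$ be the category of finite-dimensional integrable modules over a
quantum affine algebra of arbitrary type, twisted or untwisted. We construct a
rigid abelian tensor category $\CG$ whose objects are modules in $\CC$ equipped
with a grading. Forgetting the grading is a tensor functor which recovers all
simple modules and all Ext groups. The Grothendieck ring of $\CG$ is the quantum
Grothendieck ring, and every Schur--Weyl duality functor of
Kang--Kashiwara--Kim lifts to $\CG$. Thus the tensor category $\CC$ has a
$\Z$-grading. The result is stronger than the theorem of Kang--Kashiwara--Kim
even in type $A$: we show that their graded category $\T_J$, which has the
correct Grothendieck ring, does not have the correct extensions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

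Let $\CC$ be the tensor category of finite-dimensional integrable modules over
a quantum affine algebra $U'_q(\g)$. Its Grothendieck ring has a
non-commutative deformation $\mathcal K_t$, the \emph{quantum Grothendieck ring}
(\cite{Nak,VV,Her04,HL}). The introduction of \cite{KKK} records the
long-standing question whether this deformation comes from a $\Z$-grading of
$\CC$.

Kang, Kashiwara and Kim approached the question through quiver Hecke algebras.
To a family $J$ of good modules they attached a quiver Hecke algebra $R^J$ and a
tensor functor $\F\colon R^J\gmod\to\CC$. In type $A^{(1)}_{N-1}$ they localized
a quotient of $R^J\gmod$ and obtained a graded rigid tensor category $\T_J$ with
a functor $\widetilde\F$ to a subcategory $\mathcal C_J$ of $\CC$. Their main
theorem says that $\widetilde\F$ induces an isomorphism
\[
K(\T_J)/(t-1)K(\T_J)\simeq K(\mathcal C_J),
\]
where $t$ is the grading shift, and that $K(\T_J)$ is a form of the quantum
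Grothendieck ring of $\mathcal C_J$ (\cite[\S4.7]{KKK}). The first isomorphism
was extended to types $A^{(2)}$ and $B^{(1)}$ in \cite{KKKO,KKO}. These
theorems compare Grothendieck rings and simple objects. The extensions in the
two categories are different (Proposition~\ref{prop:TJ}).

Several other parts of the expected grading are known. The subcategories
$\mathcal C_Q$, each generated by finitely many fundamental modules, are
equivalent to module categories of quiver Hecke algebras (\cite{Fuj,Naoi}). The
categories $\mathcal O$ of truncated shifted Yangians have graded versions as
abelian categories (\cite{KTWWY}). In simply-laced type, the product of
$\mathcal K_t$ can be read off from Jantzen filtrations on tensor products
(\cite{FH}). Recently Negu\c t \cite{Neg} filtered the simple and standard
modules of all untwisted types by orders of vanishing in the shuffle algebra,
and Chen, Su and Xu \cite{CSX} identified the resulting graded characters with
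the $(q,t)$-characters. As far as we know, no grading of the whole tensor
category has appeared.

In this paper we construct one for every affine Kac--Moody algebra $\g$. We
define a rigid abelian tensor category $\CG$ with a shift functor $t^{1/2}$, and
an exact faithful strict tensor functor $\fg\colon\CG\to\CC$ with
$\fg\, t^{1/2}=\fg$ (Theorem~\ref{th:tensor}). They have the following
properties.

\begin{enumerate}[(1)]
\item $\fg$ induces a bijection between the simple objects of $\CG$ up to shift
and the simple objects of $\CC$, and
\[
\bigoplus_{n\in\frac12\Z}\Ext^k_{\CG}(X,t^nY)\ \simeq\ \Ext^k_{\CC}(\fg X,\fg Y)
\quad\text{for all $X,Y\in\CG$ and $k\ge0$}
\]
(Theorem~\ref{th:ext}). In particular
$K(\CG)/(t^{1/2}-1)K(\CG)\simeq K(\CC)$ as rings.
\item $K(\CG)\simeq\mathcal K_t$ over $\Z[t^{\pm1/2}]$ (Theorem~\ref{th:K}).
\item For every $J$, with no condition on its quiver, $\F$ lifts to a graded
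tensor functor with values in $\CG$, after an explicit twist of its tensor
structure (Theorem~\ref{th:SW}).
\end{enumerate}

We also prove that the simple objects give the canonical basis of
$\mathcal K_t$, and that their first extension groups lie in positive degrees
(Theorem~\ref{th:mixed}). So $\CG$ is mixed and $\fg$ is a degrading functor, as
in \cite[\S4]{BGS}. This supplement, unlike (1)--(3), uses Hernandez's
conjecture on the specialization of $(q,t)$-characters at $t=1$. Published
results suffice for all twisted types and for the untwisted types $A,B,D,E$
(\cite{Nak,FHOO}). For the remaining types the conjecture is proved in the
preprints \cite{FQ} and \cite[Theorem~D]{CSX}. We do not prove that the grading
is unique.

The construction has two steps. First we expand the Drinfeld currents at each
spectral parameter and remove invertible factors. This identifies $\CC$ with a
category of modules over a graded algebra $\A$. The step is modelled on the
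isomorphism between Hecke and quiver Hecke algebras (\cite{BK,Rou}). Local
components of the currents were studied by Young \cite{You}. Multiplying them by
Cartan-valued series is an idea of Gautam and Toledano Laredo \cite{GTL16}, and
our degrees are of the same kind as those in \cite{Neg,CSX}.

The second step is to grade tensor products. The difficulty is that there is no
workable formula for the coproduct of the Drinfeld generators. We show that none
is needed: the action on $V\otimes W$ is determined by its leading terms, up to
a unique unitriangular isomorphism (Proposition~\ref{prop:rigid}). It follows
that rescaling $\A$ according to degree is a tensor autoequivalence of $\CC$.
Related Cartan and triangular twists, depending meromorphically on a spectral
parameter, occur in \cite{GTL17,GTLW}. Ours involve no parameter and are defined
for all pairs of modules.

Section~1 collects facts on quantum affine algebras. Sections~2 and~3 carry out
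the two steps. Section~4 treats the Schur--Weyl duality functors, and Section~5
the Grothendieck ring.

\section*{Convention}

\begin{enumerate}[(i)]
\item The base field $\kk$ is an algebraic closure of $\mathbb C(q)$. It is
abstractly isomorphic to $\mathbb C$, so results for a complex $q$ of infinite
order apply.
\item Gradings are by $\frac12\Z$; doubling all degrees gives $\Z$-gradings. The
shift is given by $(t^nV)_d=V_{d-n}$.
\item We fix $c^{1/2}\in\kk^\times$ which is not a root of unity.
\item A tensor category is a $\kk$-linear monoidal category.
\end{enumerate}

\section{Quantum affine algebras and their representations}

\subsection{Drinfeld generators}

Let $\g$ be of type $X_N^{(r)}$. Let $(b_{ij})_{i,j\in I}$ be the symmetrized
Cartan matrix of $X_N$, with $b_{ii}=2d_i$ and $\min d_i=1$, and put
$q_i=q^{d_i}$. Let $\sigma$ be the diagram automorphism of order $r$, and
$\zeta$ a primitive $r$-th root of unity. Set
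\[
g_{ij}(z,w)=\prod_{s=0}^{r-1}
\frac{q^{b_{i,\sigma^sj}}z-\zeta^sw}{z-q^{b_{i,\sigma^sj}}\zeta^sw},\qquad
\beta_{ij}(l)=\frac1l\sum_{s=0}^{r-1}\zeta^{sl}
\bigl(q^{lb_{i,\sigma^sj}}-q^{-lb_{i,\sigma^sj}}\bigr).
\]
Pairing the factors indexed by $s$ and $-s$ gives
\begin{equation}\label{eq:unit}
g_{ij}(z,w)g_{ji}(w,z)=1,\qquad g_{ii}(z,z)=-1.
\end{equation}

The modules in $\CC$ are modules over the level zero quotient $U$ of
$U'_q(\g)$. With a suitable normalization of $q$, the algebra $U$ has the
following presentation (\cite{Beck,Da15}). The generators are
$E_{i,k},F_{i,k},K_i^{\pm1},h_{i,l}$ for $i\in I$, $k\in\Z$,
$l\in\Z\setminus\{0\}$. Put
\[
\psi_i^\pm(z)=\sum_k\psi^\pm_{i,k}z^{-k}
=K_i^{\pm1}\exp\Bigl(\pm\sum_{l>0}h_{i,\pm l}z^{\mp l}\Bigr).
\]
The relations are as follows.
\begin{enumerate}[({D}1)]
\item The $K_i$ and $h_{i,l}$ commute, $K_{\sigma i}=K_i$, and
$X_{\sigma i,k}=\zeta^kX_{i,k}$ for $X=E,F,h$.
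\item $K_iE_{j,k}K_i^{-1}=g_{ij}(\infty,1)E_{j,k}$ and
$[h_{i,l},E_{j,k}]=\beta_{ij}(l)E_{j,k+l}$. The same relations hold for $F$ with
$g_{ij}^{-1}$ and $-\beta_{ij}$.
\item $[E_{i,k},F_{j,l}]=\sum_{0\le s<r,\ \sigma^si=j}\zeta^{sl}
(\psi^+_{i,k+l}-\psi^-_{i,k+l})$.
\item Certain relations among the $E_{i,k}$ alone, and among the $F_{i,k}$
alone. We shall not need their form.
\end{enumerate}
The multiplication map $U^+\otimes U^0\otimes U^-\to U$ is bijective. Here $U^+$
and $U^-$ are generated by the $E_{i,k}$ and the $F_{i,k}$, and $U^0$ is the
commutative algebra in the $K_i^{\pm1},h_{i,l}$ defined by (D1). Note that
$\beta_{ii}(l)\neq0$ unless $\sigma i=i$ and $r\nmid l$, in which case
$E_{i,l}=F_{i,l}=0$.

Up to scalars, $E_i=E_{i,0}$, $F_i=F_{i,0}$ and $K_i$ are Chevalley generators
of $U_q(\g_0)$, where $\g_0$ is a simple Lie algebra with simple roots indexed
by the $\sigma$-orbits. Weights will mean weights of $\g_0$. The \emph{height}
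is the linear function on weights which is $1$ on the simple roots. It takes
values in $\frac12\Z$ and is non-negative on dominant weights. We write $U_n$
and $\End(V)_n$ for the parts of height $n$.

We use the coproduct with
\[
\Delta(K_i)=K_i\otimes K_i,\quad \Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\quad
\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,
\]
and the same formulas at the affine node. This is the coproduct of \cite{KKK},
written in the generators $e_iK_i$ and $K_i^{-1}f_i$. We need only one further
fact about it (\cite[Proposition~7.1]{Da98}, \cite[\S7.1]{Da00}):
\begin{equation}\label{eq:cop}
\Delta(h_{i,l})\in h_{i,l}\otimes1+1\otimes h_{i,l}+\sum_{n>0}U_{-n}\otimes U_n .
\end{equation}

\subsection{A vanishing lemma}

A \emph{quasi-module} is a finite-dimensional space with operators satisfying
(D1)--(D3), on which the $K_i$ are diagonalizable with eigenvalues in
$q^{\mathbb Q}$. The objects of $\CC$ are the quasi-modules satisfying (D4).

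\begin{lemma}\label{lem:van}
Let $\phi\colon V\to V'$ be a linear map between quasi-modules. If $\phi$ has
negative height and commutes with all $E_i$, or has positive height and commutes
with all $F_i$, then $\phi=0$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ has a weight. For each $i$, the space
$\Hom_\kk(V,V')$ is a finite-dimensional module over the quantum
$\mathfrak{sl}_2$ generated by $E_i,F_i,K_i^{\pm1}$. If the action is defined by
$\Delta$, then $F_i\cdot\phi=[F_i,\phi]K_i$. If it is defined by
$\Delta^{\mathrm{op}}$, then $E_i\cdot\phi=[E_i,\phi]K_i^{-1}$. Hence a non-zero
$\phi$ commuting with all $E_i$ has dominant weight, and one commuting with all
$F_i$ has antidominant weight.
\end{proof}

The next argument is a variant of the usual proof that the Serre relations hold
on integrable modules (cf.\ \cite[\S2]{GTL16}).

\begin{prop}\label{prop:serre}
Every quasi-module belongs to $\CC$.
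\end{prop}

\begin{proof}
Let $\mathcal I$ be the kernel of the map from the free algebra on the $E_{i,k}$
to $U$. We show by induction on $n\geq1$ that an element $S\in\mathcal I$ of
height $n$ acts by zero. Using (D1)--(D3), write $[S,F_i]=\sum_mS_mH_m$, where
the $S_m$ lie in the free algebra and have height $n-1$, and the $H_m\in U^0$
are linearly independent. The triangular decomposition gives
$S_m\in\mathcal I$. So the action of $S$ commutes with all $F_i$, and it
vanishes by Lemma~\ref{lem:van}. The relations among the $F_{i,k}$ are treated
symmetrically.
\end{proof}

\subsection{Loop weights}

Let $\Sigma$ be the set of orbits of $(i,a)\mapsto(\sigma i,\zeta a)$ on
$I\times\kk^\times$. We denote an orbit by any of its elements. Choose a set
$\Xi$ of representatives of $\kk^\times/\langle\zeta\rangle$ with $q\Xi=\Xi$, so
that $\Sigma\simeq I\times\Xi$. Let
$\Lambda=\bigoplus_{v\in\Sigma}\Z\epsilon_v$, write $\la_v$ for the coordinates
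of $\la\in\Lambda$, and set
\[
Y_{i,a}=\epsilon_{(i,aq_i^{-1})}-\epsilon_{(i,aq_i)},\qquad
\al_{(j,a)}=\sum_{i\in I}\bigl(\epsilon_{(i,aq^{-b_{ij}})}
-\epsilon_{(i,aq^{b_{ij}})}\bigr),\qquad n_{vw}=(\al_w)_v .
\]
Then $n_{vw}=-n_{wv}$. Let $P$ and $P^+$ be the group and the monoid generated
by the $Y_{i,a}$. Elements of $P^+$ are called dominant.

For $\la\in P$, let $\psi_i^\la(z)$ be the rational function which has order
$\la_{(i,a)}$ at each $a\in\kk^\times$ and satisfies
$\psi_i^\la(0)^{-1}=\psi_i^\la(\infty)\in q^\Z$. It is multiplicative in $\la$,
and it equals $g_{ij}(z,a)$ for $\la=\al_{(j,a)}$. We use two standard facts
(\cite{CP95,CP98,FR,Her10}). Every $V\in\CC$ is the direct sum of the
generalized eigenspaces $V_\la$, $\la\in P$, on which the $\psi_i^\pm(z)$ have
as eigenvalues the expansions of $\psi_i^\la(z)$. The simple modules are the
$L(\la)$, $\la\in P^+$, where the highest weight space of $L(\la)$ is the line
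$L(\la)_\la=\kk u_\la$.

Let $C_{ij}(z)=(z^{b_{ij}}-z^{-b_{ij}})/(z^{d_i}-z^{-d_i})$ be the quantum
Cartan matrix. If $z$ acts on $\Lambda$ by $a\mapsto aq$, then
$\al_{(j,a)}=\sum_iC_{ij}(z)Y_{i,a}$. Thus the $\al_v$ lie in $P$ and are
linearly independent. Let $\widetilde C^\pm(z)$ be the expansion of $C(z)^{-1}$
with entries in $\Z(\!(z^{\pm1})\!)$. Define a bilinear form
$\kappa\colon P\times P\to\frac12\Z$ by
\[
\sum_{m\in\Z}\kappa(Y_{i,a},Y_{j,aq^m})z^m
=\tfrac12(z^{d_i}-z^{-d_i})\bigl(\widetilde C^+_{ij}(z)+\widetilde C^-_{ij}(z)\bigr)
\qquad(a\in\Xi),
\]
and by $\kappa(Y_{i,a},Y_{j,a'})=0$ if $a,a'\in\Xi$ and $a'/a\notin q^\Z$. This
form is skew-symmetric. Multiplying by $C(z)$ on the right gives
\begin{equation}\label{eq:kappa}
\kappa(\al_v,\la)=\la_v=-\kappa(\la,\al_v).
\end{equation}

For $v=(i,a)$, define a character $\gamma_v\colon P\to\kk^\times$ by
\[
\psi_i^\la(a(1+x))=\gamma_v(\la)\,x^{\la_v}(1+O(x)).
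\]
Let $\mathfrak m$ be the maximal ideal of $\kk[[x,y]]$, and define elements of
$\mathfrak m$ by
\[
\theta_{vw}(x,y)=\sum_{a'\neq a,\ (i,a')\in w}
\log\frac{a(1+x)-a'(1+y)}{a-a'},\qquad
\ell_{vw}=\sum_{v'\in\Sigma}\theta_{vv'}\,n_{v'w}.
\]
For $w=(j,a')$, splitting $g_{ij}$ into linear factors gives
\[
g_{ij}\bigl(a(1+x),a'(1+y)\bigr)=\gamma_v(\al_w)(x-y)^{n_{vw}}\exp\ell_{vw}(x,y).
\]
Hence \eqref{eq:unit} implies
\begin{equation}\label{eq:skew}
\ell_{vw}(x,y)=-\ell_{wv}(y,x),\qquad
\gamma_v(\al_w)\gamma_w(\al_v)=(-1)^{n_{vw}},\qquad \gamma_v(\al_v)=-1.
\end{equation}

\section{A graded presentation of the category $\CC$}

\subsection{The algebra $\A$}

Let $\A$ be the algebra generated by orthogonal idempotents $1_\la$
($\la\in P$) and elements
\[
p_{v,k}1_\la\in1_\la\A1_\la,\quad e_{v,k}1_\la\in1_{\la+\al_v}\A1_\la,\quad
f_{v,k}1_\la\in1_{\la-\al_v}\A1_\la\qquad(v\in\Sigma,\ k\ge0),
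\]
subject to $p_{v,0}1_\la=\la_v1_\la$ and the following relations, imposed after
multiplication by any $1_\la$ on the right:
\begin{gather}
[p_{v,k},p_{w,l}]=0,\quad [p_{v,k},e_{w,l}]=n_{vw}e_{w,k+l},\quad
[p_{v,k},f_{w,l}]=-n_{vw}f_{w,k+l},\label{eq:L1}\\
[e_{v,k},f_{w,l}]=\delta_{vw}\,\gamma_v(\la)\Res\bigl(x^{k+l}\phi_v(x)\bigr).
\label{eq:L2}
\end{gather}
Here $\Res$ is the coefficient of $x^{-1}$, and
\[
\phi_v(x)=x^{\la_v}\exp\Bigl(-\sum_{k\geq1}p_{v,k}\,x^{-k}/k\Bigr).
\]
We grade $\A$ by
\[
\deg p_{v,k}1_\la=2k,\qquad \deg e_{v,k}1_\la=\deg f_{v,k}1_\la=2k+1+\la_v .
\]
The relations are homogeneous. Indeed, both terms on the left of \eqref{eq:L2}
have degree $2(k+l+1)+\la_v+\la_w-n_{vw}$, and for $v=w$ this is the degree of
the right side.

A finite-dimensional $\A$-module $V=\bigoplus_\la1_\la V$ is called
\emph{nilpotent} if the $p_{v,k}$ with $k\geq1$ act nilpotently and all but
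finitely many of the $p_{v,k},e_{v,k},f_{v,k}$ act by zero.

A \emph{distribution} on a space $V$ is a linear map
$X\colon\kk[[x]]\to\End V$, $\xi\mapsto X[\xi]$, which kills a power of the
maximal ideal. We identify it with $X(x)=\sum_{k\ge0}X[x^k]x^{-k-1}$, taken
modulo $\End(V)[[x]]$. So a distribution can be multiplied by a power series
with coefficients in $\End V$. On a nilpotent module we have distributions
$p_v,e_v,f_v$, given by $p_v[x^k]=p_{v,k}$ and so on. When a distribution is
applied to a series in several variables, it acts on the variable $y$. Put
\[
\Theta_v(x)=\sum_wp_w[\theta_{vw}(x,y)],\qquad
G_v(x)=(1+x)^{1/2}\exp\bigl(-\tfrac12\Theta_v(x)\bigr).
\]
The exponential is defined because $\Theta_v(0)$ is nilpotent.

\subsection{Comparison with $U$}

\begin{theorem}\label{th:local}
The category $\CC$ is isomorphic to the category of nilpotent $\A$-modules. The
isomorphism does not change the underlying spaces. It is given by
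$1_\la V=V_\la$ and
\begin{gather}
\psi_i(z)|_{V_\la}=\psi_i^\la(z)\exp\sum_{a\in\kk^\times}
p_{(i,a)}\Bigl[\log\Bigl(1-\frac{ay}{z-a}\Bigr)\Bigr],\label{eq:psi}\\
E_{i,k}=\sum_{a\in\kk^\times}E_{(i,a)}[a^k(1+x)^k],\qquad
F_{i,k}=\sum_{a\in\kk^\times}F_{(i,a)}[a^k(1+x)^k],\label{eq:EF}\\
e_v(x)=G_v(x)E_v(x),\qquad f_v(x)=G_v(x)F_v(x).\label{eq:gauge}
\end{gather}
Here $\psi_i^+(z)$ and $\psi_i^-(z)$ are the expansions of $\psi_i(z)$ at
$\infty$ and at $0$.
\end{theorem}

\begin{proof}
Let $V\in\CC$.

(a) Consider the linear map $\kk[z^{\pm1}]\to\End V$, $z^k\mapsto E_{i,k}$. By
(D2) for $h_{i,\pm r}$, its kernel is a $\kk[z^{\pm r}]$-submodule. It has
finite codimension, so it contains a non-zero ideal. The Chinese remainder
theorem gives unique distributions $E_{(i,a)}$, almost all zero, satisfying
\eqref{eq:EF}. By (D1) they depend only on the orbit of $(i,a)$. The same holds
for $F$.

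By (D3), $\psi_i^+(z)-\psi_i^-(z)$ is then killed by a non-zero polynomial. So
the two series are expansions of one rational function $\psi_i(z)$, and
$\psi^+_{i,k}-\psi^-_{i,k}$ is the sum of the residues of $z^{k-1}\psi_i(z)dz$
in $\kk^\times$. By the Chinese remainder theorem again, (D3) is equivalent to
\begin{equation}\label{eq:EFloc}
[E_v[\xi],F_w[\eta]]=\delta_{vw}\Res\Bigl(\xi(x)\eta(x)\,
\frac{\psi_i(a(1+x))}{1+x}\Bigr),\qquad v=(i,a).
\end{equation}

(b) Define $p_v[\xi]=\Res\bigl(\xi(x)\,\partial_x\log\psi_i(a(1+x))\bigr)$. On
$V_\la$, the quotient $\psi_i/\psi_i^\la$ is the exponential of a rational
function with commuting nilpotent coefficients which vanishes at $\infty$.
Hence $p_{v,0}=\la_v$, the $p_{v,k}$ with $k\geq1$ are nilpotent, and almost all
of them vanish. Partial fractions give
\[
\partial_z\log\psi_i(z)=\sum_ap_{(i,a)}\Bigl[\frac1{z-a(1+y)}\Bigr],
\]
and integrating from $\infty$ gives \eqref{eq:psi}.

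For $w=(j,a')$, the relations between the $h_{i,l}$ and the $E_{j,k}$ say that
\[
\bigl[\partial_z\log\psi_i(z),E_w[\xi]\bigr]
=E_w\bigl[\xi(y)\,\partial_z\log g_{ij}(z,a'(1+y))\bigr].
\]
We have $\partial_z\log g_{ij}(z,a'(1+y))=\sum_an_{(i,a),w}/(z-a(1+y))$. Compare
principal parts, and do the same for $F$. We find that these relations are
equivalent to \eqref{eq:L1} with $E,F$ in place of $e,f$. The case $k=0$ says
that $E_w$ and $F_w$ send $V_\la$ to $V_{\la+\al_w}$ and $V_{\la-\al_w}$, which
implies the relations with the $K_i$ in (D2). Since $G_v$ is invertible and
commutes with all $p_{w,k}$, the relations \eqref{eq:L1} for $E,F$ and for $e,f$
are equivalent.

(c) Substituting $z=a(1+x)$ in \eqref{eq:psi}, we get on $V_\la$
\[
\frac{\psi_i(a(1+x))}{1+x}
=\frac{\gamma_v(\la)\,\phi_v(x)\exp\Theta_v(x)}{1+x}
=\gamma_v(\la)\,\phi_v(x)\,G_v(x)^{-2}.
\]
By (b), $[\Theta_v(x),E_w(y)]=\ell_{vw}(x,y)E_w(y)$, and the same holds for
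$F_w$ with the opposite sign. Put $m(x,y)=\exp(-\frac12\ell_{vw}(x,y))$. By
\eqref{eq:skew},
\[
E_v(x)G_w(y)=m(x,y)G_w(y)E_v(x),\qquad F_w(y)G_v(x)=m(x,y)G_v(x)F_w(y).
\]
Therefore
\[
[e_v(x),f_w(y)]=m(x,y)\,G_v(x)G_w(y)\,[E_v(x),F_w(y)].
\]
The right side of \eqref{eq:EFloc} factors through the restriction of
$\xi(x)\eta(y)$ to $x=y$, and $m(x,x)=1$ when $v=w$. Hence \eqref{eq:EFloc} is
equivalent to \eqref{eq:L2}. We have shown that $V$ is a nilpotent $\A$-module.

(d) Conversely, let $V$ be a nilpotent $\A$-module. Define operators by
\eqref{eq:psi}--\eqref{eq:gauge}. Then $K_i=\psi_i(\infty)$ is diagonalizable
with eigenvalues in $q^\Z$. By the equivalences above, (D1)--(D3) hold, except
that the constant term of $\psi_i^-$ is $Z_iK_i^{-1}$ with
\[
Z_i=\exp\sum_ap_{(i,a)}[\log(1+y)].
\]
The operator $Z_i$ is unipotent. It is central because $\sum_an_{(i,a),w}=0$. Up
to scalars, $Z_i^{-1/2}E_i$, $F_i$ and $Z_i^{-1/2}K_i$ satisfy the relations of
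quantum $\mathfrak{sl}_2$. So $Z_i^{-1/2}K_i$ is diagonalizable
(\cite[Proposition~2.3]{Jan}), which forces $Z_i=1$. Thus $V$ is a quasi-module,
and $V\in\CC$ by Proposition~\ref{prop:serre}.

The two constructions are mutually inverse and preserve homomorphisms.
\end{proof}

From now on we identify the two categories.

\subsection{The category $\CG$}

Let $\CG$ be the abelian category of graded nilpotent $\A$-modules, with
homomorphisms of degree zero. Let $\fg\colon\CG\to\CC$ forget the grading.

For $V\in\CC$, let $\Phi V$ be the space $V$ on which a homogeneous $X\in\A$
acts by $c^{\deg X}X$. Then $\Phi$ is an automorphism of $\CC$ which does not
change the spaces $V_\la$. A grading of $V$ is the same thing as an isomorphism
$D_V\colon V\to\Phi V$ which is diagonalizable with eigenvalues in
$c^{\frac12\Z}$: the operator $D_V$ acts by $c^d$ in degree $d$.

For $\la\in P^+$, let $\widehat L(\la)=L(\la)[[x]]$ be the completed
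affinization, on which the actions of $E_{i,k},F_{i,k},h_{i,k}$ are multiplied
by $(1+x)^k$.

\begin{lemma}\label{lem:aff}
For each $n\geq1$, the module $\widehat L(\la)/x^n$ has a unique grading with
$\deg u_\la=0$ and $\deg x=2$.
\end{lemma}

\begin{proof}
The operator $\psi_i(z)$ acts on $u_\la$ by $\psi_i^\la(z/(1+x))$. Hence
$p_{v,k}u_\la=\la_vx^ku_\la$. Let $M$ be the $\A[x]$-module generated by
$u=1_\la u$ with the relations
\[
e_{v,k}u=0,\qquad p_{v,k}u=\la_vx^ku,\qquad x^nu=0.
\]
It is graded, and $1_\la M$ is spanned by the $x^ku$. So the map
$M\to\widehat L(\la)/x^n$ is injective on $1_\la M$. It is surjective by
Nakayama's lemma. Every non-zero $\A[x]$-submodule of the target contains
$x^{n-1}L(\la)$. Therefore the kernel is $\{m\in M\mid 1_\la\A m=0\}$, which is
graded. Uniqueness holds because $u_\la$ is a generator.
\end{proof}

Taking $n=1$, we regard $L(\la)$ as an object of $\CG$.

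\begin{theorem}\label{th:ext}
The simple objects of $\CG$ are the $t^nL(\la)$ with $n\in\frac12\Z$ and
$\la\in P^+$, and they are pairwise non-isomorphic. For $X,Y\in\CG$ and
$k\geq0$, the functor $\fg$ induces an isomorphism
\[
\bigoplus_n\Ext^k_{\CG}(X,t^nY)\simeq\Ext^k_{\CC}(\fg X,\fg Y).
\]
Every object of $\CC$ embeds in an object of the form $\fg X$.
\end{theorem}

\begin{proof}
Let $\mathcal O\subset\A^*$ be the coalgebra of matrix coefficients of nilpotent
modules. Then $\CC$ is the category of finite-dimensional $\mathcal O$-comodules.
The algebra $\A$ is spanned by the homogeneous monomials of the shape
$f\cdots f\,p\cdots p\,e\cdots e\,1_\la$ not involving any $p_{v,0}$. Only
finitely many of these act non-trivially on a given nilpotent module. So each
element of $\mathcal O$ has finitely many homogeneous components. Since
$\mathcal O$ is stable under $\Phi$ and $c$ is not a root of unity, these
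components lie in $\mathcal O$. Thus $\mathcal O$ is a graded coalgebra, and
$\CG$ is the category of its finite-dimensional graded comodules.

Every comodule is a union of finite-dimensional ones. So the Ext groups of $\CC$
can be computed among all comodules, by the cobar complex
$\Hom_\kk(X,Y\otimes\mathcal O^{\otimes\bullet})$. This complex is the direct
sum of its homogeneous parts, and these compute the graded Ext groups. This
proves the displayed isomorphism.

By the case $k=0$, every non-zero object of $\CG$ receives a non-zero map from
some $t^nL(\la)$. This gives the list of simple objects, which are distinguished
by their highest weight spaces. Finally, any $V\in\CC$ embeds in a direct sum of
copies of $\mathcal O$. The homogeneous components of its elements generate a
finite-dimensional graded subcomodule.
\end{proof}

The algebra $\A$ has a degree-preserving anti-involution which fixes $1_\la$ and
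$p_{v,k}$ and exchanges $e_{v,k}$ with $f_{v,k}$. It defines an exact duality
$\circledast$ on $\CG$ which preserves loop weights and reverses degrees. By
Theorem~\ref{th:ext},
\begin{equation}\label{eq:dual}
L(\la)^\circledast\simeq L(\la).
\end{equation}

\section{The tensor structure}

\subsection{Adapted actions}

Let $V,W\in\CC$. An operator on $V\otimes W$ has \emph{order} $\le n$ if it lies
in $\bigoplus_{m\le n}\End(V)_m\otimes\End W$. Its component with $m=n$ is then
called its \emph{symbol}. An operator is \emph{unitriangular} if it has order
$\le0$ and symbol $1$.

A $U$-action $\rho$ on the space $V\otimes W$ is \emph{adapted} to $(V,W)$ if
$\rho(K_i)=K_i\otimes K_i$ and
\begin{itemize}
\item $\rho(E_{i,k})$ has order $\le1$ and symbol $E_{i,k}\otimes1$,
\item $\rho(F_{i,k})$ has order $\le0$ and symbol $1\otimes F_{i,k}$,
\item $\rho(h_{i,l})$ has order $\le0$ and symbol
$h_{i,l}\otimes1+1\otimes h_{i,l}$.
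\end{itemize}
The action given by $\Delta$ is adapted. This is clear for $E_i$ and $F_i$, and
it is \eqref{eq:cop} for $h_{i,l}$. The remaining generators are multiples of
$[h_{i,k},E_i]$ and $[h_{i,k},F_i]$.

A linear map between tensor products of $m$ modules is a sum of components of
type $(n_1,\dots,n_m)$, where $n_j$ is the change of height in the $j$-th
factor. We order the types lexicographically.

\begin{lemma}\label{lem:uniq}
Let $m=2$ or $3$. If all components of a $U$-homomorphism
$V_1\otimes\dots\otimes V_m\to V'_1\otimes\dots\otimes V'_m$ have negative type,
then it is zero.
\end{lemma}

\begin{proof}
Suppose it is non-zero, and let $(n_1,\dots,n_m)$ be the largest type occurring.
We have $\sum n_j=0$. The largest components of the actions of $E_i$ and $F_i$
are $E_i\otimes1\otimes\dots\otimes1$ and $1\otimes\dots\otimes1\otimes F_i$.
The largest component of the homomorphism commutes with them, so $n_1\geq0$ and
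$n_m\leq0$ by Lemma~\ref{lem:van}. For $m\le3$, such a type is not negative.
\end{proof}

The following proposition is the main tool of the paper.

\begin{prop}\label{prop:rigid}
Let $\rho$ and $\rho'$ be adapted to $(V,W)$.
\begin{enumerate}[{\rm(i)}]
\item There is a unitriangular operator $G$ with $\rho=G\rho'G^{-1}$.
\item Let $\mathcal B\subset\End V$ be a unital subalgebra graded by height. If
all $\rho(F_i)$ and $\rho'(F_i)$ lie in $\mathcal B\otimes\End W$, then $G$ can
be taken in $\mathcal B\otimes\End W$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $A_m=\End(V)_m$ and $B_m=\End(W)_m$. The letters $E,F,h$ stand for
arbitrary generators $E_{i,k},F_{i,k},h_{i,l}$. Let $n\in\frac12\Z_{>0}$, and
assume that $\rho'-\rho$ has order $\le1-n$ on every $E$, and order $\le-n$ on
every $F$ and $h$. This holds for $n=\frac12$. We shall conjugate $\rho'$ by a
unitriangular operator so that it holds for $n+\frac12$. As the possible orders
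are bounded, this proves (i).

Denote the symbols of the differences by
\[
\partial E\in A_{1-n}\otimes B_n,\qquad \partial F\in A_{-n}\otimes B_{n-1},
\qquad\partial h\in A_{-n}\otimes B_n .
\]
The two actions of the right side of (D3) differ by an operator of order
$\le-n$. So the terms of order $1-n$ in (D3) give
\begin{equation}\label{eq:cocycle}
(1\otimes\ad F)\,\partial E=(\ad E\otimes1)\,\partial F .
\end{equation}
By Lemma~\ref{lem:van}, the maps $\ad E_i$ are jointly injective on $A_{-n}$,
and the maps $\ad F_i$ are jointly injective on $B_n$. Choose linear maps
$\pi_i\colon A_{1-n}\to A_{-n}$ with $\sum_i\pi_i\circ\ad E_i=1$ on $A_{-n}$,
and put
\[
H=\sum_i(\pi_i\otimes1)\,\partial E_i\in A_{-n}\otimes B_n .
\]
By \eqref{eq:cocycle}, $(1\otimes\ad F)H=\partial F$ for every $F$. By
\eqref{eq:cocycle} again, $\partial E-(\ad E\otimes1)H$ is killed by all
$1\otimes\ad F_i$, so it is zero. The equations
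$(1\otimes\ad F_i)H=\partial F_i$ and joint injectivity also show that $H$ has
total weight zero. In case (ii) they show that $H\in\mathcal B\otimes\End W$.

Replace $\rho'$ by $(1+H)\rho'(1+H)^{-1}$. All the assumptions are preserved,
and now $\partial E=\partial F=0$. The terms of order $1-n$ in (D2) then give
$(\ad E_i\otimes1)\,\partial h=0$ for all $i$. Hence $\partial h=0$, as
required.
\end{proof}

\subsection{The tensor autoequivalence $\Phi$}

Choose a bilinear map $\omega\colon\Lambda\times\Lambda\to\mathfrak m$ such that
\[
\omega(\al_v,\epsilon_w)=-\tfrac12\theta_{vw}(x,y),\qquad
\omega(\epsilon_v,\al_w)=\tfrac12\theta_{wv}(y,x).
\]
It exists because $\mathfrak m$ is a $\mathbb Q$-vector space, the $\al_v$ are
linearly independent, and by \eqref{eq:skew} the two conditions prescribe the
same value for $\omega(\al_v,\al_w)$. For $V,W\in\CC$, put
\[
\Omega_{V,W}=\exp\sum_{v,w}(p_v\otimes p_w)[\omega(\epsilon_v,\epsilon_w)]
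\in\End(V\otimes W).
\]
Here the first distribution acts on $x$ and the second on $y$. The sum is finite
and nilpotent, and $\Omega_{V,W}$ is natural in $V$ and $W$.

\begin{lemma}\label{lem:adapt}
Consider the structure of an object of $\CC$ on the space $V\otimes W$, with
$K_i$ acting by $K_i\otimes K_i$. It is adapted to $(V,W)$ if and only if
$e_{v,k}$, $f_{v,k}$, $p_{v,k}$ have orders at most $1,0,0$, and their symbols
are the conjugates under $\Omega_{V,W}$ of
\[
e_{v,k}\otimes1,\qquad 1\otimes f_{v,k},\qquad p_{v,k}\otimes1+1\otimes p_{v,k}.
\]
\end{lemma}

\begin{proof}
Taking symbols is an algebra homomorphism on operators of order $\le0$. By
\eqref{eq:psi} and the definition of $p_v$, the conditions on the $h_{i,l}$ and
on the $p_{v,k}$ both say that $\psi_i(z)$ has order $\le0$ and symbol
$\psi_i(z)\otimes\psi_i(z)$. Assume this. Then $G_v$ has symbol
$G_v\otimes\exp(-\frac12\Theta_v)=\exp(-\frac12\Theta_v)\otimes G_v$. By
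\eqref{eq:EF} and \eqref{eq:gauge}, the conditions on $E_{i,k}$ and $F_{i,k}$
say that $e_v(x)$ and $f_v(x)$ have the stated orders and the symbols
\[
e_v(x)\otimes\exp\bigl(-\tfrac12\Theta_v(x)\bigr),\qquad
\exp\bigl(-\tfrac12\Theta_v(x)\bigr)\otimes f_v(x).
\]
These are the required conjugates, since \eqref{eq:L1} and the choice of
$\omega$ give
\begin{align*}
[\log\Omega_{V,W},e_v(x)\otimes1]&=-\tfrac12\,e_v(x)\otimes\Theta_v(x),\\
[\log\Omega_{V,W},1\otimes f_v(x)]&=-\tfrac12\,\Theta_v(x)\otimes f_v(x).\qedhere
\end{align*}
\end{proof}

Let $c^\kappa$ be the operator acting on $V_\la\otimes W_\mu$ by
$c^{\kappa(\la,\mu)}$, and set
\[
S_{V,W}=\Omega_{V,W}\;c^\kappa\;\Omega_{\Phi V,\Phi W}^{-1}.
\]

\begin{theorem}\label{th:Phi}
There is a unique isomorphism
$T_{V,W}\colon\Phi V\otimes\Phi W\to\Phi(V\otimes W)$ in $\CC$ which has order
$\le0$ and symbol $S_{V,W}$. The pair $(\Phi,T)$ is a tensor autoequivalence of
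$\CC$.
\end{theorem}

\begin{proof}
On $\Phi(V\otimes W)$, the symbol of $e_{v,k}$ is the conjugate under
$\Omega_{V,W}$ of the operator acting on $V_\la\otimes W_\mu$ by
$c^{2k+1+\la_v+\mu_v}e_{v,k}\otimes1$. By \eqref{eq:kappa}, conjugation by
$c^{-\kappa}$ removes the factor $c^{\mu_v}$. What remains is the action of
$e_{v,k}$ on $\Phi V$. In the same way it removes the factor $c^{\la_v}$ from
$1\otimes f_{v,k}$. The symbols of the $p_{v,k}$ are already the required ones.
By Lemma~\ref{lem:adapt}, the action on $\Phi(V\otimes W)$, conjugated by
$S_{V,W}^{-1}$, is adapted to $(\Phi V,\Phi W)$. So
Proposition~\ref{prop:rigid} provides $T_{V,W}=S_{V,W}G^{-1}$ with $G$
unitriangular.

Uniqueness follows from Lemma~\ref{lem:uniq}. So does naturality: for
homomorphisms $\phi\colon V\to V'$ and $\phi'\colon W\to W'$, the homomorphism
$T_{V',W'}^{-1}(\phi\otimes\phi')T_{V,W}-\phi\otimes\phi'$ has only components
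of negative type. Also $\Phi\mathbf 1=\mathbf 1$, and $T$ is the identity when
one factor is $\mathbf 1$.

It remains to prove that
\[
T'=T_{V_1\otimes V_2,V_3}(T_{V_1,V_2}\otimes1)\quad\text{and}\quad
T''=T_{V_1,V_2\otimes V_3}(1\otimes T_{V_2,V_3})
\]
are equal. Call an operator of total weight zero \emph{triangular} if its
components have type $\le(0,0,0)$. Call its component of type $(0,0,0)$ its
diagonal. The symbol of $p_{v,k}$ on a tensor product is
$p_{v,k}\otimes1+1\otimes p_{v,k}$. Hence $S_{V_1\otimes V_2,V_3}$ and
$S_{V_1,V_2\otimes V_3}$ are triangular, with diagonals $S_{13}S_{23}$ and
$S_{12}S_{13}$, where the operators $S_{jk}=S_{V_j,V_k}$ commute. It follows
that $T''$ is triangular with diagonal $S_{12}S_{13}S_{23}$.

For $T'$, write $T_{V_1\otimes V_2,V_3}=S_{V_1\otimes V_2,V_3}G^{-1}$. The
components of $G-1$ satisfy $n_1+n_2<0$. We claim that they also satisfy
$n_1\le0$. Let $\mathcal B$ be the algebra of operators of order $\le0$ on
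$V_1\otimes V_2$. On a module $\Phi M$, the operator $F_i$ is a polynomial in
the operators $f_{v,k}$ and $p_{v,k}$ of $M$. Apply Lemma~\ref{lem:adapt} to
$V_1\otimes V_2$ and to $V_1\otimes(V_2\otimes V_3)$. We see that $F_i$ acts on
both $\Phi(V_1\otimes V_2)\otimes\Phi V_3$ and $\Phi(V_1\otimes V_2\otimes V_3)$
by elements of $\mathcal B\otimes\End V_3$. The operator
$S_{V_1\otimes V_2,V_3}$ lies in this algebra too. So the claim follows from
Proposition~\ref{prop:rigid}\,(ii).

Thus $G$ is triangular with diagonal $1$, and $T'$ is triangular with the same
diagonal as $T''$. Lemma~\ref{lem:uniq}, applied to $(T'')^{-1}T'-1$, gives
$T'=T''$.
\end{proof}

\subsection{Tensor products and rigidity in $\CG$}

For $V,W\in\CG$ put
\[
D_{V\otimes W}=T_{V,W}(D_V\otimes D_W)\colon V\otimes W\to\Phi(V\otimes W).
\]
This operator has order $\le0$. By the naturality of $\Omega$, its symbol is
\begin{equation}\label{eq:symb}
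\Omega_{V,W}\;c^\kappa(D_V\otimes D_W)\;\Omega_{V,W}^{-1}.
\end{equation}

\begin{theorem}\label{th:tensor}
The operator $D_{V\otimes W}$ defines a grading of $V\otimes W$. With this
product $\CG$ is a rigid abelian tensor category, $\fg$ is an exact faithful
strict tensor functor, and $(t^nV)\otimes W=t^n(V\otimes W)=V\otimes t^nW$.
\end{theorem}

\begin{proof}
Let $\mathscr E$ be the category of all pairs $(V,D_V)$ with $V\in\CC$ and
$D_V\colon V\to\Phi V$ an isomorphism. By Theorem~\ref{th:Phi}, the formula
above makes $\mathscr E$ a tensor category. It is rigid, because $\CC$ is rigid
and tensor functors preserve duals. We must show that its full subcategory $\CG$
is closed under tensor products and duals.

Let $D_V^u$ be the unipotent part of $D_V$. Homogeneous elements of $\A$ act by
eigenvectors for conjugation by $D_V$. So $D_V^u$ commutes with $\A$, and $D^u$
is an automorphism of the identity functor of $\mathscr E$. By \eqref{eq:symb},
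$D^u_{V\otimes W}$ has order $\le0$ and symbol $D_V^u\otimes D_W^u$.
Lemma~\ref{lem:uniq} gives $D^u_{V\otimes W}=D_V^u\otimes D_W^u$. Thus $D^u$ is
a tensor automorphism. Its value on a dual of $V$ is therefore the inverse
transpose of $D_V^u$. Hence the pairs with diagonalizable $D_V$ form a rigid
tensor subcategory.

An object of this subcategory splits according to the classes of the eigenvalues
of $D_V$ in the group $\kk^\times/c^{\frac12\Z}$. By \eqref{eq:symb}, these
classes multiply under tensor products. So the subcategory is graded by this
group, and $\CG$ is its neutral component. The neutral component is closed under
tensor products and duals. The other assertions follow from the definitions.
\end{proof}

\section{Schur--Weyl duality functors}

\subsection{Graded lifts of the functors $\F$}

We recall the construction of \cite[\S3]{KKK}. Let $J$ index a family of
spectral shifts $L(\la_j)$ of good modules. Let $d_{ij}$ be the order of the
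pole of the normalized R-matrix at the pair $(L(\la_i),L(\la_j))$, so that
$d_{ii}=0$. For $\nu\in J^n$, let $\widehat V_\nu$ be the completed tensor
product of the $\widehat L(\la_{\nu_k})$. It is free over
$\kk[[x_1,\dots,x_n]]$. Over the fraction field it is generated by the tensor
product $u_\nu$ of the highest weight vectors.

The quiver Hecke algebra $R^J(\beta)$ has generators $e(\nu),x_k,\tau_k$, where
$\nu$ runs over the sequences of content $\beta\in\Z_{\geq0}^{\oplus J}$. It
acts on the right on $\widehat V^{\otimes\beta}=\bigoplus_\nu\widehat V_\nu$.
Let $r_k$ be the normalized R-matrix in positions $k$ and $k+1$. It exchanges
$x_k$ with $x_{k+1}$ and sends $u_\nu$ to $u_{s_k\nu}$. With
$(i,j)=(\nu_k,\nu_{k+1})$, the generator $\tau_k$ acts on $\widehat V_\nu$ by
\[
(x_k-x_{k+1})^{d_{ij}}r_k\quad(i\neq j),\qquad
(r_k-1)(x_k-x_{k+1})^{-1}\quad(i=j).
\]
The degree of $e(\nu)\tau_k$ is $d_{ij}+d_{ji}$ in the first case and $-2$ in
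the second, and $\deg x_k=2$. The functor is
$\F(M)=\widehat V^{\otimes\beta}\otimes_{R^J(\beta)}M$. Concatenation of
sequences gives its tensor constraint $\F(M)\otimes\F(M')\simeq\F(M\circ M')$.

In \cite{KKK} the first formula may contain a further unit
$c_{ij}(x_k,x_{k+1})$. To remove it, order $J$ and multiply $\widehat V_\nu$ by
$\prod_{k<l,\ \nu_k<\nu_l}c_{\nu_k\nu_l}(x_k,x_l)$. This gives an isomorphic
functor and changes its tensor constraint by a central unit. So the next theorem
covers all choices of the $c_{ij}$.

Let $\mathsf B$ be the bilinear form on $\Z^{\oplus J}$ with
$\mathsf B(i,j)=\kappa(\la_i,\la_j)-d_{ij}$. As in \cite[\S4.5]{KKK}, we twist
the convolution product by a shift. For graded modules $M$ over $R^J(\beta)$ and
$M'$ over $R^J(\beta')$, put $M\star M'=t^{\mathsf B(\beta,\beta')}M\circ M'$.

\begin{theorem}\label{th:SW}
There is a tensor functor $\F^{\mathrm{gr}}\colon(R^J\gmod,\star)\to\CG$ which
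commutes with the shifts and satisfies $\fg\,\F^{\mathrm{gr}}=\F$. Its tensor
constraint is that of $\F$, multiplied by a central unit of the completion of
$R^J(\beta)\otimes R^J(\beta')$.
\end{theorem}

\begin{proof}
Regard $\widehat V_\nu$ as a pro-object of $\CC$. By Lemma~\ref{lem:aff} and
Theorem~\ref{th:tensor}, its truncations are compatibly graded. We get an
isomorphism $D_\nu\colon\widehat V_\nu\to\Phi\widehat V_\nu$ with
$D_\nu x_k=c^2x_kD_\nu$. Put
\[
\Omega_\nu=\prod_{k<l}\exp\omega(\la_{\nu_k},\la_{\nu_l})(x_k,x_l),\qquad
\kappa_\nu=\sum_{k<l}\kappa(\la_{\nu_k},\la_{\nu_l}),\qquad
d_\nu=\sum_{k<l}d_{\nu_k\nu_l}.
\]
On the highest weight space of a tensor product, the grading operator equals its
symbol \eqref{eq:symb}. Induction on $n$ gives
$D_\nu(\Omega_\nu u_\nu)=c^{\kappa_\nu}\Omega_\nu u_\nu$. Define
\[
D'_\nu=c^{d_\nu-\kappa_\nu}\,\Omega_\nu^{-1}D_\nu\,\Omega_\nu,\qquad
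D'=\bigoplus_\nu D'_\nu .
\]
Then $D'_\nu$ also defines gradings on the truncations of $\widehat V_\nu$, and
$D'_\nu u_\nu=c^{d_\nu}u_\nu$.

Let $\tilde r\colon\widehat V_\nu\to\widehat V_{s_k\nu}$ be the action of
$(x_k-x_{k+1})^{d_{ij}}r_k$, where now $i=j$ is allowed. It is a morphism of
pro-objects, so it is also a morphism
$\Phi\widehat V_\nu\to\Phi\widehat V_{s_k\nu}$. Hence $(D')^{-1}\tilde rD'$ is a
$U$-homomorphism which exchanges $x_k$ with $x_{k+1}$ and commutes with the
other variables. It is determined by its value at $u_\nu$. Since
$d_{s_k\nu}-d_\nu=d_{ji}-d_{ij}$, this value is
$c^{-d_{ij}-d_{ji}}\tilde r(u_\nu)$. So
$D'\tilde r=c^{d_{ij}+d_{ji}}\tilde rD'$. It follows that
\[
D'(mX)=c^{\deg X}D'(m)X
\]
for $m\in\widehat V^{\otimes\beta}$ and homogeneous $X\in R^J(\beta)$. Therefore
$D'\otimes c^{\deg}$ is well defined on $\F(M)$. It is a grading, because
$\F(M)$ is a quotient of a finite direct sum of shifted truncations of the
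$\widehat V_\nu$. This defines $\F^{\mathrm{gr}}(M)$.

Let $\nu$ and $\nu'$ have contents $\beta$ and $\beta'$. The series
$\Omega_{\nu,\nu'}=\Omega_{\nu*\nu'}/(\Omega_\nu\otimes\Omega_{\nu'})$ is a
product over the pairs of one position in $\nu$ and one in $\nu'$. These series
are equivariant for permutations of $\nu$ and of $\nu'$. So they define a
central unit $\Omega_{\beta,\beta'}$ of the completion of
$R^J(\beta)\otimes R^J(\beta')$. The map $T$ commutes with the $x_k$ by
naturality, so
\[
c^{\mathsf B(\beta,\beta')}D'_{\nu*\nu'}
=\Omega_{\nu,\nu'}^{-1}\;T\,(D'_\nu\otimes D'_{\nu'})\;\Omega_{\nu,\nu'} .
\]
Thus $\Omega_{\beta,\beta'}^{-1}$, followed by the constraint of $\F$, is a
graded isomorphism
$\F^{\mathrm{gr}}(M)\otimes\F^{\mathrm{gr}}(M')\to\F^{\mathrm{gr}}(M\star M')$.
It is associative and unital because $\Omega_{\beta,\beta'}$ is multiplicative
in each argument.
\end{proof}

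\subsection{The category $\T_J$}

The category $\T_J$ of \cite[\S4.5]{KKK} does not have the property stated in
Theorem~\ref{th:ext}.

\begin{prop}\label{prop:TJ}
We have $\Ext^1_{\T_J}(\mathbf 1,t^2\mathbf 1)\neq0$, whereas
$\Ext^1_{\CC}(\mathbf 1,\mathbf 1)=0$.
\end{prop}

\begin{proof}
A module whose only weight is $0$ is killed by all the Chevalley generators
$e_i,f_i$ of $U'_q(\g)$. This proves the second assertion.

Recall that $\T_J$ is obtained from the Serre quotient $R^J\gmod/\ker\F$ by
identifying certain one-dimensional modules $L_a=L(a,a+N-1)$ with $\mathbf 1$.
All $x_k$ and $\tau_k$ act on $L_a$ by zero, and $\F(L_a)\simeq\mathbf 1$. Let
$X=\kk[z]/(z^2)\otimes L_0$, where every $x_k$ acts by $z$ and every $\tau_k$ by
zero. It is an extension of $L_0$ by $t^2L_0$.

Suppose that it splits in $\T_J$. By the definition of morphisms there, the
extension $X\circ L$ splits in the Serre quotient for some convolution product
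$L$ of the $L_a$. The central element $\sum_kx_k$ acts naturally on the Serre
quotient. It is zero on $L_0\circ L$, hence on the split extension. But it acts
on $X\circ L$ by $Nz$. The image of $Nz$ is $t^2L_0\circ L$, which is not killed
by $\F$. This is a contradiction.
\end{proof}

\section{The Grothendieck ring of $\CG$}

\subsection{Graded characters}

Let $\mathcal Y_t$ be the $\Z[t^{\pm1/2}]$-algebra with basis $[\la]$,
$\la\in P$, and product $[\la][\mu]=t^{\kappa(\la,\mu)}[\la+\mu]$. For $i\in I$,
let $\mathcal K_{i,t}$ be the subalgebra generated by
\[
[Y_{i,a}]+[Y_{i,a}-\al_{(i,aq_i)}],\qquad[\pm Y_{j,a}]\qquad(a\in\Xi,\ j\neq i).
\]
The quantum Grothendieck ring is $\mathcal K_t=\bigcap_i\mathcal K_{i,t}$. For
$r=1$ this is the ring of Hernandez (\cite{Her04}, see also \cite[\S3]{FHOO}),
up to the convention $t\leftrightarrow t^{-1}$. For $r>1$ it is the ring of type
$X_N^{(1)}$ with spectral parameters in $\Xi$. By \cite{Her04}, the terms of
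maximal height in a non-zero element of $\mathcal K_t$ are dominant.

The \emph{graded character} of $V\in\CG$ is
\[
\chi_t(V)=\sum_{\la,d}\dim(V_\la)_d\;t^d\,[\la]\in\mathcal Y_t .
\]
To restrict to rank one, we need to be able to change the constants in
\eqref{eq:L2}.

\begin{lemma}\label{lem:const}
Let $\Sigma'\subset\Sigma$, $Q'=\bigoplus_{v\in\Sigma'}\Z\al_v$ and
$\la_0\in P$. Let $k_v\in\kk^\times$, and let $\varepsilon$ be an alternating
bicharacter of $Q'$. Consider the relations \eqref{eq:L1}, \eqref{eq:L2} for
$v,w\in\Sigma'$ and $\la=\la_0+\beta$, $\beta\in Q'$. By rescaling the
generators, one can multiply each $\gamma_v(\la)$ by
$k_v\varepsilon(\al_v,\beta)$ without changing anything else.
\end{lemma}

\begin{proof}
After ordering $\Sigma'$, write
$\varepsilon(\al,\beta)=\eta(\al,\beta)/\eta(\beta,\al)$ for a bicharacter
$\eta$ with $\eta(\al_v,\al_v)=1$. Multiply $e_{v,k}1_\la$ by
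$k_v\eta(\al_v,\beta)$, and $f_{v,k}1_\la$ by $\eta(\beta,\al_v)^{-1}$. Both
terms of $[e_{v,k},f_{w,l}]1_\la$ are then multiplied by
$k_v\,\eta(\al_v,\beta)\,\eta(\beta,\al_w)^{-1}\eta(\al_v,\al_w)^{-1}$. For
$v=w$ this is $k_v\varepsilon(\al_v,\beta)$.
\end{proof}

Suppose that two quantum affine algebras give the same matrix
$(n_{vw})_{v,w\in\Sigma'}$. By \eqref{eq:skew}, their constants on cosets of
$Q'$ differ by factors of the kind allowed in the lemma.

\begin{theorem}\label{th:K}
The map $\chi_t$ is an isomorphism of $\Z[t^{\pm1/2}]$-algebras
$K(\CG)\simeq\mathcal K_t$. The functor $\fg$ induces a ring isomorphism
\[
K(\CG)/(t^{1/2}-1)K(\CG)\simeq K(\CC).
\]
\end{theorem}

\begin{proof}
The second assertion follows from Theorems~\ref{th:ext} and~\ref{th:tensor}.

The joint eigenvalues of $D_{V\otimes W}$ and the $p_{v,0}$ can be read from
their symbols. So \eqref{eq:symb} shows that $\chi_t$ is multiplicative. It is
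injective because
\begin{equation}\label{eq:tri}
\chi_t(L(\la))=[\la]+\text{terms of lower height}.
\end{equation}
By induction on height, \eqref{eq:tri} also shows that the classes of the
$L(Y_{i,a})$ generate $K(\CG)$.

Suppose first that $\g$ has type $A_1^{(1)}$. The module $L(Y_{i,a})$ has two
loop weights, $Y_{i,a}$ and $Y_{i,a}-\al_{(i,aq)}$, each of multiplicity one. By
\eqref{eq:dual} both lie in degree zero. So the image of $\chi_t$ is
$\mathcal K_t$ in this case.

In general, fix $i\in I$, and take $\Sigma'=\{i\}\times\Xi$. Write $\bar\la$ for
the restriction of $\la$ to $\Sigma'$. It is a loop weight for type $A_1^{(1)}$
with parameter $q_i$, and $\la\mapsto\bar\la$ is injective on each coset
$\Gamma$ of $Q'$. Let $V\in\CG$. By Lemma~\ref{lem:const}, the generators
indexed by $\Sigma'$ make $V_\Gamma=\bigoplus_{\la\in\Gamma}V_\la$ a graded
nilpotent module of type $A_1^{(1)}$. We let the generators with spectral
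parameter outside $\Xi$ act by zero. By the first case, the graded character of
this module is a $\Z[t^{\pm1/2}]$-linear combination of products
\[
\prod_k\bigl([\bar Y_{i,a_k}]+[\bar Y_{i,a_k}-\bar\al_{(i,a_kq_i)}]\bigr)
\qquad(a_k\in\Xi)
\]
supported on $\bar\Gamma$.

For such a product, choose $\mu\in P$ with $\bar\mu=0$ and
$\mu+\sum_kY_{i,a_k}\in\Gamma$. Then $\mu$ is a combination of the $Y_{j,a}$
with $j\neq i$ and $a\in\Xi$. So the element
\[
[\mu]\prod_k\bigl([Y_{i,a_k}]+[Y_{i,a_k}-\al_{(i,a_kq_i)}]\bigr)
\]
belongs to $\mathcal K_{i,t}$. Up to one overall power of $t^{1/2}$, it has the
same coefficients as the product in rank one. Indeed, by \eqref{eq:kappa},
$\kappa(\la+\beta,\la'+\beta')-\kappa(\la,\la')$ depends only on $\bar\la$,
$\bar\la'$ and $\beta,\beta'\in Q'$, and it is given by the same formula as in
rank one. Summing over $\Gamma$, we get $\chi_t(V)\in\mathcal K_{i,t}$. Hence
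the image of $\chi_t$ lies in $\mathcal K_t$.

Finally, take a non-zero element of $\mathcal K_t$. Its terms of maximal height
are dominant. By \eqref{eq:tri} we can remove them by subtracting an element of
the image. Heights of dominant elements lie in $\frac12\Z_{\geq0}$, so this
process terminates. Thus $\chi_t$ is surjective.
\end{proof}

\subsection{Simple objects and the canonical basis}

Assume for the moment that $r=1$. Write a dominant $\la$ as
$\sum_kY_{i_k,a_k}$, with $a_l/a_k\notin q^{\Z_{>0}}$ for $k<l$. Let
$M(\la)\in\CG$ be the tensor product of the $L(Y_{i_k,a_k})$ in this order,
shifted so that its highest weight vector has degree zero. The underlying module
is the local Weyl module (\cite{CM}). This means that it is universal among
finite-dimensional modules generated by a vector which is killed by all
$E_{i,k}$ and on which $\psi_i(z)$ acts by $\psi_i^\la(z)$.

A fundamental module has only one dominant loop weight (\cite{FM}). Hence
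$\chi_t(L(Y_{i,a}))$ is the unique element of $\mathcal K_t$ whose only dominant
term is $[Y_{i,a}]$, and $\chi_t(M(\la))$ is the $(q,t)$-character of the
standard module. Let the bar involution fix every $[\la]$ and invert $t^{1/2}$.
The \emph{canonical basis} $\{L_t(\la)\}$ of $\mathcal K_t$ is the unique
bar-invariant family with
\[
\chi_t(M(\la))=L_t(\la)+\sum_\mu P_{\la\mu}(t)L_t(\mu),\qquad
P_{\la\mu}\in t\Z[t],
\]
where $\mu$ runs over dominant elements of lower height (\cite{Nak,Her04}).
Hernandez's conjecture states that $L_t(\la)|_{t=1}$ is the $q$-character of
$L(\la)$ for all $\la$. Its status was recalled in the introduction.

\begin{theorem}\label{th:mixed}
Let $\g$ be of type $X_N^{(r)}$, and assume that Hernandez's conjecture holds
for $X_N^{(1)}$. Then the following hold for all $\la,\mu\in P^+$.
\begin{enumerate}[{\rm(i)}]
\item $\chi_t(L(\la))=L_t(\la)$.
\item $\Ext^1_{\CG}(L(\la),t^nL(\mu))=0$ for $n\le0$.
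\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $r=1$.

(i) We use induction on the height of $\la$. Let
$P'_\mu\in\Z_{\geq0}[t^{\pm1/2}]$ be the graded multiplicity of $L(\mu)$ in
$M(\la)$. Then
\[
L_t(\la)-\chi_t(L(\la))=\sum_{\mu\neq\la}(P'_\mu-P_{\la\mu})L_t(\mu).
\]
The left side is bar-invariant by \eqref{eq:dual}, so each $P'_\mu-P_{\la\mu}$
is bar-invariant. Its coefficients in non-positive degrees are non-negative,
hence all its coefficients are non-negative. By the assumption it vanishes at
$t=1$. Therefore it is zero.

(ii) Let $0\to t^nL(\mu)\to X\to L(\la)\to0$ be non-split. Applying
$\circledast$ and a shift exchanges $\la$ with $\mu$ and preserves $n$. So we
may assume that the height of $\mu$ is at most that of $\la$. Lift $u_\la$ to a
vector $u\in X_\la$ of degree zero. It is killed by all $E_{i,k}$ and generates
$X$. If $p_{v,k}u\neq0$ for some $v$ and some $k\geq1$, then $\mu=\la$ and
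$n=2k>0$. Otherwise $X$ is a quotient of $M(\la)$. The quotient map has degree
zero, since it is determined by its value on the highest weight vector. So $t^n$
occurs in $P'_\mu=P_{\la\mu}$, and $n>0$.

Now let $r>1$. For type $X_N^{(1)}$, consider the Serre subcategory of graded
modules whose loop weights are supported on $I\times\Xi$. If
$v\notin I\times\Xi$, then $e_v$ and $f_v$ act by zero on these modules, and so
does $p_v$ by \eqref{eq:L2}. Apply Lemma~\ref{lem:const} with $\Sigma'=\Sigma$
on each coset. It identifies this subcategory with $\CG$ as an abelian category,
compatibly with shifts and graded characters. (For $q$-characters of simple
modules, this comparison is the theorem of \cite{NW}.) Both assertions now
follow from the untwisted case.
\end{proof}

\end{document}
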